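\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Select}{\mathrm{Select}}
\newcommand{\Work}{\mathrm{Work}}

\title{Collective Best-First Search with Linear Speedup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study collective best-first search: $k$ agents walk in an unknown binary tree whose keys increase away from the root, and must visit the $n$ nodes with the smallest keys. We give a randomized algorithm that does so in
\[
O\!\left(\frac nk+D\log^5(2kD)\right)
\]
expected rounds, where $D$ is the depth of these nodes. A team that knows the tree needs $\Omega(n/k+D)$ rounds. For one agent we obtain the optimal bound $O(n)$. This determines the randomized travel cost of the explorable heap selection problem of Karp, Saks and Wigderson (1986), improves on the previous $O(n\log^3n)$, and answers a question of Borst, Dadush, Huiberts and Kashaev. The proofs use random pivots along an Euler tour and a multiscale allocation of agents driven by the median key.
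\end{abstract}

\section{Introduction}

Suppose that $k$ agents stand at the root of a tree that is too large to be explored in full. Each node has a key, revealed when its parent is visited, and keys increase along every path from the root. The team only cares about the nodes with small keys. This is the situation in branch-and-bound, where the nodes to be examined are those whose lower bound is below the unknown optimum. Best-first search examines exactly these nodes, but it is sequential, and it may travel a distance $\Theta(n^2)$ to examine $n$ of them. \textit{Can best-first search be parallelized when moving has a cost?}

We use the synchronous model of collective tree exploration \cite{FGKP06}. In each round every agent may traverse one edge, and communication, memory and computation are free. The goal of \emph{collective best-first search} is to visit the $n$ nodes with the smallest keys. If they have depth at most $D$, with equality for one of them, then any team needs $\Omega(n/k+D)$ rounds.

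Collective tree exploration is the special case where $n$ is the size of the whole tree. For that case, Cosson and Massouli\'e \cite{CM26} recently achieved $2n/k+O(D\log^2k)$ rounds. Their algorithm would solve our problem if the $n$-th smallest key were given. Without that key, an agent cannot tell whether the node it is visiting is useful.

\paragraph{Main result.}
We show that linear speedup remains possible, with an additive term that is nearly linear in the depth. Throughout, the tree and its keys are fixed before the algorithm draws its random bits.

\begin{theorem}[Collective best-first search]\label{thm:team}
There is a randomized algorithm for $k\ge1$ agents, knowing neither $n$ nor $D$, that visits the $n$ smallest nodes of any heap-ordered binary tree in
\[
O\!\left(\frac nk+D\log^4(2D)\log(2kD)\right)
\]
expected rounds.
\end{theorem}

The algorithm is thus always within a factor $O(\log^5(2kD))$ of the offline optimum, and within a constant factor once $n\ge kD\log^5(2kD)$. Arbitrary degrees cost one more logarithm in the second term (Section~\ref{sec:notations}).

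The leading term was not known to be achievable even for $k=1$. That case is the \emph{explorable heap selection} problem of Karp, Saks and Wigderson \cite{KSW86}, for which we remove the second term altogether.

\begin{theorem}[Explorable heap selection]\label{thm:one}
There is a randomized algorithm with which one agent visits and identifies the $n$ smallest nodes of any heap-ordered binary tree in $O(n)$ expected moves.
\end{theorem}

Borst, Dadush, Huiberts and Kashaev \cite{BDHK25} asked whether this problem has a superlinear lower bound when memory is unrestricted. Theorem~\ref{thm:one} shows that, for randomized algorithms, it does not.

\paragraph{Technical challenges.}
Given a threshold, depth-first search visits the nodes below it at constant cost per node. The expensive part is to find thresholds that are neither too low nor too high. They are found recursively, and a constant overhead at each of $\log n$ scales would already be too much. Our single-agent algorithm rests on a dichotomy. If the useful nodes lie in two or more regions, a threshold computed in a random region also clears part of another one, so only a fraction of the work is passed to the recursion. If they lie in one region, the useful part of the frontier has contracted, and the contraction pays for the attempt. No work is spent on a scale at which neither event occurs.

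A team faces a further difficulty. In exploration, agents leave a subtree when it is finished. Here no subtree is ever known to be finished, and one that is abandoned may have to be resumed. We let the agents follow a fractional configuration, as in \cite{CM26}, and at every step we penalize the half of its mass that sits on the largest keys. Exponential weights at every scale ensure that the team is penalized little more than any fixed path from the root. A path leading to a useful node is penalized only when half of the mass is on useful nodes, apart from a total time that is nearly linear in $D$. It remains to turn useful mass into useful work while losing only a constant factor over all the scales together.

\paragraph{Related works.}
Collective tree exploration was introduced in \cite{FGKP06} with a competitive ratio of $O(k/\log k)$. The ratio was lowered to $O(\sqrt k)$ in \cite{CM24} and to $O(\log^2k)$ in \cite{CM26}. A version with predictions of subtree sizes is studied in \cite{CHMV26}. All of these works visit the entire tree. In that special case the guarantee of \cite{CM26} is sharper than ours, and it is deterministic and asynchronous.

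When a processor can jump to any discovered node, the $n$ smallest nodes can be selected in $O(n)$ time \cite{Fre93}. The parallel problem goes back to Karp and Zhang \cite{KZ93}, and it can be solved in $O(n/k+D\log^2(nk))$ time on an EREW PRAM \cite{HPP99}. With constant space per processor, \cite{PPSV15} obtains $O((n/k+D\log k\log n)D\log^2n)$. These algorithms hand nodes from one processor to another regardless of their distance in the tree. Theorem~\ref{thm:team} gives a bound of the same form as \cite{HPP99} when every edge must be walked.

For one walking agent, \cite{KSW86} gave algorithms using $n\exp(O(\sqrt{\log n}))$ moves, and \cite{BDHK25} gave a randomized algorithm using $O(n\log^3n)$ moves. Both use polylogarithmic memory. Ours does not, and it cannot, since memory $s$ forces $\Omega(n\log_sn)$ moves \cite{BDHK25}.

Several ingredients come from earlier work. Testing a threshold by a truncated depth-first search is from \cite{KSW86}. Computing it in a random subtree is from \cite{BDHK25}, and is related to Chan's optimization technique \cite{Cha99}. Decomposing the tree by depth at several scales appears in \cite{OS14}. Our weight update is the fixed-share rule of \cite{HW98}.

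\section{Notations and preliminaries}\label{sec:notations}

\subsection{Notations}
The tree has root $r$, and $|v|$ is the depth of node $v$. Every node is its own ancestor and descendant. Keys are distinct, and we identify a node with its key, so that ``$u$ is below $\lambda$'' always refers to keys. The $n$ smallest nodes are \emph{good}. All other nodes, and the value $+\infty$, are \emph{bad}. We let $D$ be the largest depth of a good node, or $1$ if $n=1$.

We assume that the tree is the complete infinite binary tree. Missing nodes are replaced by imaginary ones, with keys larger than all real keys, and moves to them are skipped. In \cite{KSW86,BDHK25} a key is seen only at the node itself. This changes costs by a constant factor, since an agent can inspect both children in four moves.

A node with many children can be replaced by a path whose $i$-th node carries a complete binary tree on the children of ranks $2^{i-1},\dots,2^i-1$. Each new node gets a key just below those of its descendants. This multiplies $n$ by $O(1)$ and $D$ by $O(\log(2n))$. Hence Theorem~\ref{thm:one} holds for all finite degrees, and Theorem~\ref{thm:team} holds with the bound $O(n/k+D\log^6(2kD))$. (If $n>(2kD)^2$, then $D\log^6n=O(n/k)$.)

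\subsection{Segments and sweeps}
A \emph{segment} $W$ is a finite walk in the tree in which some entries are marked \emph{pending}. The pending entries are distinct nodes with known keys, and none is an ancestor of another. We use the following terms.
\begin{itemize}
\item The \emph{length} $|W|$ is the number of entries.
\item The \emph{top} is the shallowest node of $W$. It is an ancestor of all the entries.
\item The \emph{domain} $U(W)$ is the set of descendants of the pending entries.
\item The \emph{label} is the smallest pending key, which equals $\min U(W)$.
\end{itemize}
To \emph{open} a visited pending entry $v$ with children $c,c'$ is to replace it by $(v,c,v,c',v)$, where only $c$ and $c'$ are pending. This removes $v$ from the domain and adds $4$ to the length. Starting from the segment $(r)$, openings maintain an Euler tour. Cutting a segment into consecutive subsegments partitions its domain.

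A \emph{sweep} of $W$ with threshold $\lambda$ and budget $q$ walks along $W$ and runs a depth-first search from each pending entry, entering only nodes strictly below $\lambda$. It stops once it has found $q$ nodes of $U(W)$. If it finds fewer, it has found all the nodes of $U(W)$ below $\lambda$. A sweep takes $O(|W|+q)$ moves, including the return. The nodes it finds can then be opened without further moves.

The two theorems follow from the next two statements, which are proved in Sections~\ref{sec:one} and~\ref{sec:team}.

\begin{proposition}[Selection in a segment]\label{prop:select}
There are an integer constant $C$ and a randomized procedure $\Select(W,n)$ with the following property. Given a segment $W$ with a pending entry, one agent, starting and ending at the first entry of $W$, visits and identifies the $n$ smallest nodes of $U(W)$ in at most $C(n+|W|)$ expected moves.
\end{proposition}

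\begin{proposition}[One epoch]\label{prop:epoch}
There are integer constants $k_0,Q,c$ with the following property. Let $k\ge k_0$ and $h\ge1$, and let $T$ be a multiple of $Q^3h^22^h$. There is an algorithm depending only on $k,h,T$ that runs for at most $2T$ rounds, and that visits all good nodes with probability at least $0.99$ whenever
\[
D\le2^h\qquad\text{and}\qquad T\ge c\max\left\{n/k,\;2^hh^4\log(kT)\right\}.
\]
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:team} and~\ref{thm:one}]
Theorem~\ref{thm:one} is Proposition~\ref{prop:select} with $W=(r)$. If $n$ is unknown, we try $n=1,2,4,\dots$ at a constant factor in cost. This also proves Theorem~\ref{thm:team} for $k<k_0$.

For $k\ge k_0$, run independent epochs $h=1,2,\dots$ with $T_h=c'2^hh^4(h+\lceil\log k\rceil)$, returning to the root after each one. The constant $c'$ is a multiple of $Q^3$, large enough that $T_h\ge c2^hh^4\log(kT_h)$ for all $h$ and $k$. Let $h^*$ be the first $h$ with $2^h\ge D$ and $T_h\ge cn/k$. Since $2\le T_{h+1}/T_h\le64$, we have $T_{h^*}=O(n/k+D\log^4(2D)\log(2kD))$. The expected number of rounds is $O(T_{h^*})\sum_{i\ge0}(64/100)^i$.
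\end{proof}

\section{One agent: algorithm and analysis}\label{sec:one}

\subsection{Algorithm description}
Let $H_a$ be the $a$-th harmonic number, with $H_0=0$. Fix integers $K$ and $m$ such that
\[
m=50K^2,\qquad \frac{6(8H_m+2)}{K}\le\frac1{16}.
\]
Any large $K$ will do. The \emph{size} of a call $\Select(W,n)$ is
\[
N=n+\frac{|W|}{70K}.
\]
In this section, the good nodes are the $n$ smallest nodes of the initial domain of the call.

Each call opens nodes in its own copy of $W$. After every batch of openings, it checks whether $n$ opened nodes are below the label of $W$. This happens exactly when all good nodes are opened, and the call then terminates. The call proceeds in \emph{phases}. Between phases the agent stands at an entry of $W$ called the \emph{cursor}, initially the first entry. If that entry is opened, the cursor stays at its first copy. A phase has up to three stages.

\medskip\noindent\textbf{a) Scale.}
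For $s=1,2,4,\dots$, let the \emph{window} $I$ consist of the entries at most $ms$ positions away from the cursor. Let $\lambda$ be the smallest pending key outside $I$, or $+\infty$ if there is none. Sweep $I$ with threshold $\lambda$ and budget $2Ks$, opening nothing.
\begin{itemize}
\item If the sweep finds fewer than $2Ks$ nodes, then all nodes of the initial domain below $\lambda$ have been visited. If there are at least $n$ of them, terminate. Otherwise $\lambda$ is good, and we pass to the next $s$.
\item If it finds $2Ks$ nodes, keep the current $s$, $I$ and $\lambda$. This happens at the latest when $I=W$.
\end{itemize}
The last value of $s$ is the \emph{scale} of the phase. If $s=1$, open the smallest pending entry, which is good and lies in $I$, and end the phase.

\medskip\noindent\textbf{b) Pivots.}
Cut $I$ into at most $m$ consecutive \emph{parts} of length at most $3s$. Let $\mathcal A$ be the set of parts that have a pending entry. While $|\mathcal A|\ge2$ and fewer than $Ks$ nodes have been opened in the phase, do the following. Draw $P\in\mathcal A$ uniformly at random. Compute the $s$-th smallest node $\pi_P$ of $U(P)$ by calling $\Select(P,s)$. Then sweep $I$ with threshold $\pi_P$ and budget $Ks$.
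\begin{itemize}
\item If the sweep finds fewer than $Ks$ nodes, the pivot is \emph{near}. Open these nodes and $\pi_P$.
\item Otherwise the pivot is \emph{far}. Set $\lambda\leftarrow\min\{\lambda,\pi_P\}$. Using one sweep per part, remove from $\mathcal A$ every part whose domain has fewer than $s$ nodes below $\pi_P$.
\end{itemize}

\medskip\noindent\textbf{c) Cleanup.}
This stage is run only if fewer than $Ks$ nodes have been opened in the phase, so that $|\mathcal A|\le1$. Sweep each part of $I$ with threshold $\lambda$ and budget $Ks$, and open all the nodes found. Move the cursor to the part left in $\mathcal A$, if there is one.

\medskip
A near pivot opens at least $s$ nodes, and a far pivot removes $P$ from $\mathcal A$. So a phase has at most $K+m$ pivots, and it makes $O(s)$ moves outside its recursive calls.

Stage (b) opens fewer than $2Ks$ nodes, and these are the smallest nodes of $U(I)$. By stage (a), they are also the smallest nodes of $U(W)$. Hence
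\begin{equation}\label{eq:near}
\text{a near pivot opens only good nodes, unless it terminates the call.}
\end{equation}

\subsection{Bounding the scales: a contraction argument}

\begin{lemma}[Sum of the scales]\label{lem:scales}
In every execution, the sum $X$ of the scales of the phases with $s\ge2$ is at most $6N/K$.
\end{lemma}

\begin{proof}
Let $R$ be the largest distance along $W$ from the cursor to a good pending entry. Initially $R\le|W|$. At the start of a phase of scale $s\ge2$, we have
\begin{equation}\label{eq:R}
R>ms/2,
\end{equation}
because the value of $\lambda$ tried at $s/2$ was a good pending entry outside that window. A phase of scale $1$ opens one good node and raises $R$ by at most $4$. Consider now a phase of scale $s\ge2$ that does not terminate the call.

Such a phase opens at least $Ks$ nodes. This is clear if stage (c) is not run. Otherwise, the final value of $\lambda$ had at least $Ks$ nodes of $U(I)$ below it at the start of the phase. Either all of them get opened, or some sweep of stage (c) uses its whole budget. We distinguish two cases.

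\emph{Stage (c) is not run, or the final $\lambda$ is good.} By \eqref{eq:near}, all opened nodes are good. The scales of these phases therefore sum to at most $n/K$. The cursor stays in the window, so $R$ grows by at most $ms$, plus $4$ per opened node.

\emph{Stage (c) is run and the final $\lambda$ is bad.} Every pending entry outside $I$ is at least $\lambda$, hence bad. Every part outside $\mathcal A$ has fewer than $s$ nodes below $\lambda$, and stage (c) opens them all. So all good pending entries end up in the remaining part, together with the cursor. That part has length at most $3s+8Ks\le ms/4$. By \eqref{eq:R}, $R$ drops by at least $ms/4$.

The total growth of $R$ is at most $mn/K+4n$. The phases of the second case, and by \eqref{eq:R} the terminating phase, are paid for by the initial value of $R$ and by this growth. Therefore
\[
X\le\frac nK+\frac4m\left(|W|+\frac{mn}K+4n\right)\le\frac{6n}K+\frac{4|W|}{50K^2}\le\frac{6N}K.\qedhere
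\]
\end{proof}

\subsection{Bounding the recursion and finishing the proof of Proposition~\ref{prop:select}}

\begin{lemma}[Recursive work]\label{lem:rec}
Let $Y$ be the sum, over all pivots of a call, of the scale at which the pivot is drawn. Then $\E Y\le0.85N$.
\end{lemma}

\begin{proof}
Condition on the history before a draw, and let $a=|\mathcal A|\ge2$. The tree is fixed, so the values $\pi_P$ for $P\in\mathcal A$ are determined. The rank $j$ of the drawn value among them is uniform in $\{1,\dots,a\}$. A near pivot opens at least $s$ nodes in each of $j$ parts. A far pivot leaves exactly $j-1$ parts in $\mathcal A$.

Define the \emph{gain} of the pivot to be $\min\{j,2\}$ if it is near, and $8(H_a-H_{j-1})$ if it is far. The latter is at least $8(a-j+1)/a$. The expected gain is thus at least
\[
\frac1a\sum_{j=1}^a\min\left\{j,\,2,\,\frac{8(a-j+1)}a\right\}
\ge2-\frac1a-\frac1a\sum_{i\ge1}\left(2-\frac{8i}a\right)_+
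\ge2-\frac12-\frac14=\frac54.
\]
Now weight each gain by its scale. By \eqref{eq:near}, the near pivots contribute at most $n+2X$ in total. Within a phase the gains of the far pivots telescope, so these contribute at most $8H_mX$. The number of pivots is bounded by Lemma~\ref{lem:scales}, and summing the conditional expectations gives
\[
\frac54\,\E Y\le n+(8H_m+2)\frac{6N}K\le\frac{17}{16}N.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:select}]
There are at most $n$ phases of scale $1$. By Lemma~\ref{lem:scales}, a call makes at most $C_1N$ moves outside its recursive calls, including the final return, for some constant $C_1$.

A recursive call at scale $s$ is made on a part of length at most $3s+4Ks\le7Ks$. Its size is therefore at most $1.1s$, which is at most $N/2$ by Lemma~\ref{lem:scales}. By induction on $\lfloor\log_2N\rfloor$, the expected cost of a call is at most $16C_1N$, since
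\[
C_1N+16C_1\cdot1.1\cdot\E Y\le C_1N\,(1+16\cdot1.1\cdot0.85)\le16C_1N.\qedhere
\]
\end{proof}

\section{Many agents: algorithm and analysis}\label{sec:team}

\subsection{Algorithm description}
Let $A=10^5$ and $k_0=2A$, and let $Q$ be a large integer depending only on $A$ and $C$. Define
\[
\kappa=\lfloor k/2\rfloor,\qquad B=Q^3h^2,\qquad\eta=\frac1{8h},\qquad C'=8C+66.
\]
We use $\kappa$ agents as \emph{scouts} and $\kappa$ as \emph{workers}.

\paragraph{Cells.}
For $|v|<2^{h+1}$ and $0\le j\le h$, the level-$j$ \emph{anchor} of $v$ is its ancestor at depth
\[
2^j\max\{0,\lfloor|v|/2^j\rfloor-1\}.
\]
Its distance to $v$ is less than $2^{j+1}$, and is at least $2^j$ unless it is the root. The nodes that share a level-$j$ anchor form a level-$j$ \emph{cell}. The level-$j$ anchor determines the level-$(j+1)$ anchor, so each cell of level $j+1$ is partitioned into \emph{subcells} of level $j$. There is one cell of level $h$, and a cell of level $0$ has at most three nodes. A path of length at most $D$ from the root changes level-$j$ cell at most $D/2^j$ times.

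\paragraph{Clocks.}
The epoch consists of $T$ rounds called \emph{ticks}, some of which are preceded by a \emph{pause} in which agents are relocated. For each $j<h$, the ticks are divided into level-$j$ \emph{shifts} of $Q^2h2^j$ ticks, and into level-$j$ \emph{blocks} of $B2^j$ ticks. A block thus consists of $Qh$ shifts. A pause belongs to the shifts and blocks that contain the next tick. Within a pause, rules (a) to (d) below are applied in this order, each from high levels to low levels.

\medskip\noindent\textbf{a) Masses.}
A cell is \emph{known} once it contains the root or a child of an opened node. The cell of level $h$ is always \emph{active} and has mass $\kappa$. Each cell $c$ of level $j+1$ stores a probability vector $q_c$ on its known subcells. It is uniform when $c$ first becomes active, and is extended by zeros when new subcells become known. At the start of each level-$j$ block in which $c$ is active, set
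\[
p_c=\left(1-\frac{\eta^2}4\right)q_c+\frac{\eta^2}4\cdot(\text{uniform on the known subcells}),\qquad y_b=y_c\,p_c(b).
\]
For the duration of that block, a known subcell $b$ is \emph{active} if its mass $y_b$ is at least $A$, and \emph{light} otherwise. The light subcells of $c$ form its \emph{pool}. The light cells and the active cells of level $0$ are called \emph{terminal}. They are disjoint, and their masses sum to $\kappa$.

\medskip\noindent\textbf{b) Pieces.}
The team maintains a set of segments called \emph{pieces}, initially the single piece $(r)$. A piece \emph{lies in} the cells that contain its top. It is discarded if it has no pending entry or if its top has depth at least $2^{h+1}$. A piece is either \emph{frozen} or \emph{available}.

Whenever an available piece of length more than $2^j$ lies in an active cell of level $j$, it is cut into two halves whose lengths differ by at most one. Consider a half whose top is separated from the old top by the cells of some level, and let $i$ be the highest such level. If the level-$(i+1)$ cell containing both tops is active, the half is frozen until the end of the current level-$i$ block. No other piece is ever frozen.

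The \emph{label} of a light cell is the smallest label of an available piece lying in it, or $+\infty$ if there is none. A piece or a light cell is \emph{good} if its label is good.

\medskip\noindent\textbf{c) Scouts.}
At the start of its block, each active cell $b$ of level less than $h$ receives $\lfloor y_b\rfloor$ of the scouts of its parent cell, at its anchor. In an active cell of level $0$, a scout then visits all the nodes of the cell. The available pieces lying there are single entries. They are opened, and cut by rule (b), until no available piece is left in the cell.

\medskip\noindent\textbf{d) Workers.}
The cell of level $h$ has $\kappa$ workers. Let $c$ be an active cell of level $j+1$ with $x_c$ workers. At the start of each level-$j$ shift, it divides them among its active subcells and its pool. A recipient of mass $y$ gets $x_cy/y_c$ workers, randomly rounded up or down with exact expectation. (Lay the shares end to end, and place the workers at unit spacing with a fresh uniform offset.) Workers sent to an active cell of level $0$ wait.

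The workers of the pool start at the anchor of $c$ and perform \emph{steps} during the ticks of the shift. To begin a step, a worker releases the cell it holds, if any. Among the cells of the pool that no worker holds, it takes the one with the smallest label. It then calls $\Work(P,j)$ on the available piece $P$ with the smallest label in that cell. If there is no such cell or piece, it waits for one tick instead. Simultaneous choices are handled one worker at a time. A step still running at the end of the shift is abandoned.

A piece is \emph{$j$-short} if its length is less than $2^{j-3}$. The procedure $\Work(P,j)$ starts and ends at the anchor of the level-$(j+1)$ cell in which $P$ lies. It has two cases.
\begin{itemize}
\item \emph{Task}, if $P$ is not $j$-short. Let $\ell=|P|$. Walk to $P$, which takes at most $2^{j+2}+\ell\le33\ell$ moves. Run $\Select(P,\ell)$ for at most $4C\ell$ moves, walk back, and wait until exactly $C'\ell$ ticks have passed. If $\Select$ finished, the task \emph{succeeds}, and the $\ell$ smallest nodes of $U(P)$ are now opened in $P$. By Markov's inequality this has probability at least $1/2$.
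\item \emph{Loop}, if $P$ is $j$-short (so $j\ge4$). Walk to the anchor of the level-$j$ cell $b$ in which $P$ lies. For $Qh2^j$ ticks, repeatedly call $\Work(P',j-1)$, where $P'$ is the available $j$-short piece in $b$ with the smallest label. Wait if there is none. Let the last call finish, and walk back.
\end{itemize}
By rule (b), every call $\Work(P,j)$ has $|P|\le2^{j+1}$. Induction on $j$ shows that it lasts at most $3Qh2^j$ ticks, provided $Q\ge C'$.

\medskip\noindent\textbf{e) Losses.}
At tick $t$, the \emph{price} of a light cell is its label, and the price of an active cell of level $0$ is $+\infty$. Let $\lambda_t$ be a median price: the terminal cells of price at most $\lambda_t$ have mass at least $\kappa/2$, and so do those of price at least $\lambda_t$. The latter have \emph{loss} $1$, and the other terminal cells have loss $0$. The loss of an active cell $c$ of positive level is the $p_c$-average of the losses of its subcells. At the end of each block of its subcells, $c$ sets
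\[
q_c(b)\propto p_c(b)\,e^{-\eta g_b},
\]
where $g_b\in[0,1]$ is the average loss of $b$ over the block.

\medskip
Consider a pause in which $j$ is the highest level starting a shift. Every agent that has to move remains within distance $O(2^j)$ of the anchor of its level-$(j+1)$ cell. The pause therefore takes $O(2^j)$ rounds, with a constant depending only on $C$. In total the pauses take $\sum_{j<h}O(2^j)\cdot T/(Q^2h2^j)\le T$ rounds. So the epoch lasts at most $2T$ rounds, and a cell never has more than $7kT$ known subcells.

\begin{lemma}[Light cells are closed]\label{lem:closed}
From the first tick of a block in which $b$ is light until the end of that block, an available piece can appear in $b$ only by the cutting of an available piece lying in $b$. In particular, the label of $b$ does not decrease during this time.
\end{lemma}

\begin{proof}
Let $j$ be the level of $b$. All larger cells containing $b$ are active. So a half that enters $b$ from outside is frozen at some level $i\ge j$, and it becomes available only at a boundary between level-$j$ blocks. A half can be frozen at a level $i<j$ inside $b$ only while $b$ is active, and that freeze expires by the end of the same level-$j$ block.
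\end{proof}

\subsection{Proof strategy}
Let $\Gamma_t$ be the total mass of the good light cells at tick $t$. A step, task or loop is \emph{good} if it is called on a good piece. Let $G$ be the total number of ticks that workers spend in good steps. The first proposition says that failure requires much good mass. The second converts good mass into good steps, and the third shows that there cannot be many good steps.

\begin{proposition}[Critical path]\label{prop:path}
If $D\le2^h$ and some good node is never opened, then
\[
\sum_t\Gamma_t\ge\frac\kappa2\left(\frac{3T}8-O\!\left(2^hh^4\log(kT)\right)\right).
\]
\end{proposition}

\begin{proposition}[Rounding]\label{prop:round}
$\displaystyle\E\sum_t\Gamma_t\le\frac{12\kappa T}A+2A\left(\E G+\frac{2\kappa T}Q\right)$.
\end{proposition}

\begin{proposition}[Good steps]\label{prop:work}
$\displaystyle\E G\le12C'n+\frac{47\kappa T}Q$.
\end{proposition}

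They are proved in Section~\ref{sec:path}, Appendix~\ref{sec:round} and Section~\ref{sec:work}, respectively.

\begin{proof}[Proof of Proposition~\ref{prop:epoch}]
If $c$ is large enough, Proposition~\ref{prop:path} shows that failure implies $\sum_t\Gamma_t\ge\kappa T/8$. By the other two propositions and Markov's inequality, this has probability at most
\[
\frac{96}A+\frac{784A}Q+\frac{192AC'n}{\kappa T}.
\]
This is less than $0.01$ if we choose first $Q$ and then $c$ large enough.
\end{proof}

\subsection{The critical path: a regret argument}\label{sec:path}
We first recall the guarantee of the fixed-share rule. Let $\Lambda=\ln(28kT/\eta^2)$.

\begin{lemma}[Regret in one cell]\label{lem:regret}
Let $b$ be a level-$j$ subcell of $c$. Among the level-$j$ blocks in which $c$ is active, take $M$ consecutive ones, with $b$ known at the start of the first. Let $\bar g=\sum_{b'}p_c(b')g_{b'}$ be the average loss of $c$ over a block. Summing over the $M$ blocks,
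\[
\sum(\bar g-g_b)\le\eta M+\Lambda/\eta.
\]
\end{lemma}

\begin{proof}
The normalizing factor in rule (e) is at most $1-\eta\bar g+\eta^2/2\le e^{-\eta\bar g+\eta^2/2}$, and $1-\eta^2/4\ge e^{-\eta^2/2}$. So each block multiplies $p_c(b)$ by at least $e^{\eta(\bar g-g_b)-\eta^2}$. This quantity starts at $e^{-\Lambda}$ or more, and never exceeds $1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:path}]
Let $v^*$ be a good node that is never opened. At all times, exactly one piece has $v^*$ in its domain. We call it the \emph{critical} piece, and we call its top the \emph{pointer}. The critical piece is good. The pointer is an ancestor of $v^*$ and only moves downward. A level-$j$ block is \emph{stable} if the pointer does not change level-$j$ cell during it, pauses included. At most $\sum_{j<h}(D/2^j)B2^j=hDB$ ticks belong to an unstable block.

A level-$j$ block is \emph{regular} if it and all the blocks containing it are stable, and if the level-$(j+1)$ cell of the pointer is active. Let $f_h(t)$ be the loss of the cell of level $h$ at tick $t$, so that $f_h(t)\ge1/2$. For $j<h$, let $f_j(t)$ be the loss of the level-$j$ cell of the pointer if the level-$j$ block of $t$ is regular. Otherwise let $f_j(t)=f_{j+1}(t)$.

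Fix a level-$j$ cell $b$ with parent $c$. We claim that the regular level-$j$ blocks with the pointer in $b$ are consecutive among those in which $c$ is active. Indeed, take a level-$j$ block lying between two of them. Any block containing it, including itself, either contains one of the two or lies between them. In the first case it is stable by regularity. In the second case it is stable because the pointer stays in $b$.

Lemma~\ref{lem:regret} therefore applies to each of the at most $D/2^j+1$ level-$j$ cells met by the pointer. It gives
\[
\sum_t\bigl(f_{j+1}(t)-f_j(t)\bigr)\le\eta T+\left(\frac D{2^j}+1\right)B2^j\,\frac\Lambda\eta\le\frac T{8h}+16h2^hB\Lambda.
\]
Summing over $j<h$,
\begin{equation}\label{eq:f0}
\sum_tf_0(t)\ge\frac{3T}8-16h^22^hB\Lambda.
\end{equation}

Consider a tick $t$ all of whose blocks are stable. Then $f_0(t)$ is the loss of the terminal cell containing the pointer. The critical piece is available, since it can be frozen only during an unstable block. By rule (c), its terminal cell is not an active cell of level $0$. So that cell is light, and its price is good. If $f_0(t)=1$, then $\lambda_t$ is at most this price, and hence $\Gamma_t\ge\kappa/2$. By \eqref{eq:f0}, the number of such ticks is at least
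\[
\frac{3T}8-16h^22^hB\Lambda-hDB=\frac{3T}8-O\!\left(2^hh^4\log(kT)\right).\qedhere
\]
\end{proof}

\subsection{The cost of good steps}\label{sec:work}
Pieces are cut but never merged. This lets us bound the tasks of all levels together.

\begin{lemma}[Tasks]\label{lem:tasks}
The expected total duration of the good tasks that run to completion is at most $12C'n$.
\end{lemma}

\begin{proof}
Let $\Psi$ be the total length of the good pieces. It starts at $1$, and cutting does not increase it. Consider a successful good task on a piece of length $\ell$. If the piece is still good afterwards, then all $\ell$ opened nodes are good, and $\Psi$ grows by $4\ell$. The lengths of these tasks sum to at most $n$. Otherwise $\Psi$ drops by $\ell$. Counting also the openings by scouts, $\Psi$ grows by at most $4n$ in total. So the lengths of all successful good tasks sum to at most $n+(4n+1)\le6n$.

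Whether a task will run to completion is determined when it starts, because its duration and the end of the shift are then fixed. Given the past, it succeeds with probability at least $1/2$. The lengths of the completed good tasks thus sum to at most $12n$ in expectation.
\end{proof}

A completed good loop in a level-$j$ cell is \emph{fatal} if, when it ends, no good available $j$-short piece lies in that cell. Fatal loops are rare because short pieces are created only in small active cells.

\begin{lemma}[Fatal loops]\label{lem:fatal}
There are at most $12\kappa T/(B2^j)$ fatal loops of level $j$.
\end{lemma}

\begin{proof}
From its creation until it is cut, a piece keeps its top, and its length and label do not decrease. Let a fatal loop of level $j$ be called on $P$, and suppose that $P$ is not the initial piece. Then $P$ was $j$-short when created, so it is a half of a piece of length less than $2^{j-2}$. That piece was cut in an active cell of level less than $j-2$. Its level-$(j-2)$ cell $e$ was therefore active too. The \emph{source} of the loop is the pair formed by $e$ and the level-$(j-2)$ block of the cut.

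The top of $P$ is a descendant of the anchor of $e$, at distance less than $2^{j-1}+2^{j-2}<2^j$. So its level-$j$ anchor is an ancestor of the anchor of $e$, and has one of at most two possible depths. Loops with a given source thus take place in at most two cells.

We claim that two fatal loops in the same cell $b$ cannot have the same source. They do not overlap in time, since a light cell is held by at most one worker. Say that the first is called on $P_1$ and the second on $P_2$. Let $e'$ be the level-$j$ cell containing $e$. It is active throughout the level-$j$ block in which $P_1$ and $P_2$ are created.
\begin{itemize}
\item If $b=e'$, no loop runs in $b$ during that block. By the end of the block, $P_2$ exists and is available.
\item If $b\ne e'$, then $P_1$ and $P_2$ are frozen until the same moment, namely the end of the block at the highest level separating $b$ from $e'$.
\end{itemize}
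In both cases $P_2$ is available throughout the first loop. It is then good and $j$-short, since it still is when the second loop starts. So the first loop is not fatal, which proves the claim.

Each level has at most $\kappa$ active cells at a time, so there are at most $\kappa T/(B2^{j-2})$ sources. Each accounts for at most two fatal loops, and the initial piece accounts for at most one more.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:work}]
Consider a completed good loop of level $j$ that is not fatal. Its tasks turn $j$-short pieces into pieces of length less than $2^j$, which are not cut. By Lemma~\ref{lem:closed}, no new available piece appears in its cell. A good available $j$-short piece is therefore present throughout. Hence the loop never waits for a piece, and all the calls it makes directly are good. It follows that every tick of a good step is of one of four kinds.
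\begin{itemize}
\item \emph{It belongs to an abandoned step.} A worker abandons at most one step per shift, which lasts at most a fraction $3/Q$ of the shift. This gives at most $3\kappa T/Q$ ticks.
\item \emph{It belongs to a fatal loop.} A loop of level $j$ lasts at most $3Qh2^j$ ticks. By Lemma~\ref{lem:fatal}, this gives at most $h\cdot36Qh\kappa T/B\le36\kappa T/Q$ ticks.
\item \emph{It belongs to the initial or final walk of a completed loop.} At level $j$ these walks take at most $2^{j+3}$ ticks, out of at least $Qh2^j$. Over the $h$ levels, this gives at most $8\kappa T/Q$ ticks.
\item \emph{It belongs to a completed good task.} These are bounded by Lemma~\ref{lem:tasks}.\qedhere
\end{itemize}
\end{proof}

\section*{Conclusion}
We showed that one walking agent can perform best-first search at linear expected cost, and that $k$ agents can perform it in
\[
O\!\left(\frac nk+D\log^5(2kD)\right)
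\]
expected rounds. The leading term is, up to a constant factor, that of a team that knows the tree and all its keys. Both results are for randomized algorithms on a tree fixed in advance, and we made no attempt to reduce the constants. We do not know whether the additive term can be lowered to the $O(D\log^2k)$ of \cite{CM26}, or whether a similar guarantee holds for asynchronous agents. Our median rule relies on a common clock.

\paragraph{AI disclosure.}
This paper, including its proofs, was written by an AI system.

\appendix
\section{Proof of Proposition~\ref{prop:round}}\label{sec:round}
An active cell $c$ is \emph{starved} at a tick if $x_c<y_c/2$. We first show that rounding errors do not accumulate over the levels.

\begin{lemma}[Few pools are starved]\label{lem:starved}
At each tick $t$, the pools of the starved cells have expected total mass at most $12\kappa/A$.
\end{lemma}

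\begin{proof}
Using independent auxiliary randomness, descend from the cell of level $h$ to a terminal cell, choosing subcells according to the vectors $p_c$ in force at tick $t$. Given the execution, each terminal cell is reached with probability equal to its mass divided by $\kappa$. Follow the ratio $\rho=x_c/y_c$ along the active cells of this descent. It starts at $1$. Stop updating it when the descent enters a light cell, or as soon as $|\rho-1|>1/2$.

The roundings in force at tick $t$ were drawn in order of decreasing level, and the masses of each level were fixed before the rounding of that level. Condition on the history before the rounding of level $j$, and on the descent down to level $j$. Suppose that the descent passes there from $c$ to an active cell $b$, and that $\rho$ has not been stopped. Then $\E x_b=\rho y_b$, so the ratio is a martingale.

The variance of $x_b$ is at most the distance from $\rho y_b$ to the nearest integer. Since $\rho y_c=x_c$ is an integer and $\rho\le3/2$,
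\[
\operatorname{Var}\left(\frac{x_b}{y_b}\right)\le\frac32\cdot\frac{\min\{1,y_c-y_b\}}{y_b^2}\le3\left(\frac1{y_b}-\frac1{y_c}\right),
\]
where the last step uses $y_b\ge1$. Along any descent these bounds telescope to at most $3/A$. By Chebyshev's inequality, the final ratio differs from $1$ by more than $1/2$ with probability at most $12/A$. This event occurs whenever the descent ends in the pool of a starved cell.
\end{proof}

\begin{lemma}[Workers find the good cells]\label{lem:hold}
Suppose that a pool has $x$ workers during a shift, and $g$ good cells at the end of the shift. Then at every tick of the shift, at least $\min\{x,g\}$ of these workers are in good steps.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:closed}, no cell of the pool turns from bad to good during the shift. Suppose that some worker is not in a good step. When it last chose, every good cell was held by another worker. From then on, a worker that releases a cell which is still good takes it again, because it is the only free good cell. So each of the $g$ cells is held by a worker in a good step.
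\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:round}]
Fix an active cell $c$ and one block of its pool, and let $w$ be the mass of the pool. At the start of the $i$-th shift of the block, let $u_i$ be the minimum of $\lceil w\rceil$ and the number of good cells in the pool. Define $u_{Qh+1}$ in the same way at the end of the block. By Lemma~\ref{lem:closed}, the sequence $u_i$ is nonincreasing. Light cells have mass less than $A$, so the good mass of the pool during shift $i$ is at most $A\min\{w,u_i\}$.

Let $x$ be the number of workers given to the pool for shift $i$. The function $\min\{\cdot,u_i\}$ is affine between consecutive integers. So if $c$ is not starved, then, conditionally on the history before the rounding,
\[
\E\min\{x,u_i\}=\min\left\{\frac{x_cw}{y_c},\,u_i\right\}\ge\frac12\min\{w,u_i\}.
\]
The good mass of the pool during the shift is then at most $2A\,\E\min\{x,u_i\}$. By Lemma~\ref{lem:hold}, at each tick of the shift,
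\[
\min\{x,u_i\}\le(\text{number of workers of the pool in good steps})+(u_i-u_{i+1}).
\]

Over the block, the differences $u_i-u_{i+1}$ sum to at most $w+1$. Over the pools of one level, the quantities $w+1$ sum to at most $2\kappa$. A shift is a fraction $1/(Qh)$ of a block, so over all ticks and all $h$ levels the differences contribute at most $2\kappa T/Q$. The pools of cells that are not starved thus contribute at most $2A(\E G+2\kappa T/Q)$ to $\E\sum_t\Gamma_t$. By Lemma~\ref{lem:starved}, the other pools contribute at most $12\kappa T/A$.
\end{proof}

\end{document}
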